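\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title{Reebless foliations and tight contact pairs in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every positive contact pair on a closed $3$-manifold gives rise to a foliation. This removes the tightness hypothesis from Massoni's converse to the Eliashberg--Thurston theorem. We then prove Massoni's conjecture that a manifold with a positive pair of tight contact structures carries a Reebless foliation. An example shows that this foliation cannot always be found near the plane field of the pair.

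The proofs rest on a volume estimate. It shows that, after a small deformation of the pair, this plane field is uniquely integrable outside finitely many closed curves.
\end{abstract}

\section{Introduction}

We work on a closed, connected, oriented $3$-manifold $M$. Foliations have codimension one, and both foliations and contact structures are cooriented. Our purpose is to prove the following.

\begin{mainthm}
Let $(\xi_-,\xi_+)$ be a contact pair on $M$, and let $\upsilon$ be a vector field positively transverse to both contact structures.
\begin{enumerate}
\item There is an aspherical $C^0$-foliation transverse to $\upsilon$.
\item If $\xi_-$ and $\xi_+$ are tight, then $M$ carries a Reebless $C^0$-foliation.
\end{enumerate}
\end{mainthm}

Massoni~\cite{Mas24} proved the first item when one of $\xi_\pm$ is tight, or when they are everywhere transverse, and he conjectured the second.

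\subsection{Overview and motivations}

A \textbf{contact pair} $(\xi_-,\xi_+)$ consists of a negative and a positive contact structure. It is \textbf{positive} if some vector field is positively transverse to both, and \textbf{tight} if both are tight. A \textbf{$C^0$-foliation} is a topological foliation whose leaves are $C^1$ and tangent to a continuous plane field. It is \textbf{aspherical} if no leaf is a sphere, and \textbf{Reebless} if it has no Reeb component.

\paragraph{From foliations to contact pairs.}
Eliashberg and Thurston~\cite{ET} approximated aspherical $C^2$ foliations by positive contact pairs. Bowden~\cite{Bow} and Kazez--Roberts~\cite{KR17} extended this to $C^0$-foliations. For a Reebless foliation the pair can be taken tight, by Colin~\cite{Col} and Bowden~\cite{Bow}.

\paragraph{From contact pairs to foliations.}
Colin and Firmo~\cite{CF} pushed $\xi_\pm$ along a vector field $X\in\xi_-\cap\xi_+$. For pairs in a certain normal form, they showed that both converge to one continuous plane field. Massoni~\cite{Mas24} constructed this \textbf{unstable plane field} $\eta_u$ for every positive pair. It need not be uniquely integrable. Under the hypotheses recalled above he nevertheless approximated it by foliations, by extending the branching foliations of Burago--Ivanov~\cite{BI} to singular flows; see also the survey~\cite{Mas26}. Massoni and Zung~\cite{MZ} have since given a version on manifolds with boundary, for pairs transverse to a nonwandering flow.

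\paragraph{Tight pairs.}
Colin and Firmo proposed tight positive pairs as a contact analogue of Reebless foliations. They obtained a Reebless foliation from such a pair \emph{provided that $\eta_u$ is uniquely integrable}. The statement without this proviso is conjectured in~\cite[\S1.3.1]{Mas24}, as one step of a contact approach to the $L$-space conjecture. The weaker question of whether $M$ is irreducible is~\cite[Problem 5.9]{CH}.

\subsection{Statement of results}

\subsubsection{Integrating the unstable plane field}

Every positive pair can be deformed, by a $C^0$-small path of positive pairs, into what we call a \emph{prepared} pair (Definition~\ref{def:prep} and Lemma~\ref{lem:prep}). For these pairs, unique integrability can fail only along a link.

\begin{thmintro}\label{thm:unique}
For a prepared pair there is a finite union $\Lambda$ of attracting closed orbits of $X$ such that, on $M\setminus\Lambda$, the plane field $\eta_u$ is uniquely integrable and tangent to a $C^0$-foliation.
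\end{thmintro}

It then remains to match the leaves that arrive at $\Lambda$ from its two sides. This can always be done.

\begin{thmintro}\label{thm:approx}
The unstable plane field of every positive contact pair can be $C^0$-approximated by aspherical $C^0$-foliations.
\end{thmintro}

Since $\eta_u$ is transverse to $\upsilon$, this gives the first item of the Main Theorem. With~\cite{Bow,KR17} we obtain:

\begin{corintro}
A vector field on $M$ is transverse to an aspherical $C^0$-foliation if and only if it is transverse to a positive and to a negative contact structure.
\end{corintro}

\subsubsection{Reebless foliations}

\begin{thmintro}\label{thm:reebless}
If $M$ carries a tight positive contact pair, then it carries a Reebless $C^0$-foliation. In particular, $M$ is irreducible or is $S^1\times S^2$.
\end{thmintro}

A Reebless foliation on an atoroidal manifold has no torus leaf, so it is taut up to isotopy (see~\cite{CKR}). Together with~\cite{Col,Bow}, this yields:

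\begin{corintro}
Let $M\neq S^1\times S^2$. Then $M$ carries a Reebless $C^0$-foliation if and only if it carries a tight positive contact pair. If $M$ is atoroidal, both conditions are equivalent to the existence of a taut foliation.
\end{corintro}

A refined form of the conjecture~\cite[Conjecture 4.5]{Mas24} also predicts that, for a tight pair, $\eta_u$ is approximated by foliations without rationally nullhomologous Reeb components. That part is false. In particular, the foliation of Theorem~\ref{thm:reebless} cannot be required to lie near $\eta_u$.

\begin{thmintro}\label{thm:example}
Every nontrivial principal circle bundle over $T^2$ carries a positive pair of universally tight contact structures such that every $C^0$-foliation close enough to $\eta_u$ has a Reeb component with rationally nullhomologous core.
\end{thmintro}

\subsection{Discussion and further directions}

The idea behind Theorem~\ref{thm:unique} is the following. The plane field $\eta_u$ lies within $O(e^{-cN})$ of a smooth plane field built from $N$ units of time of the flow. We bound the transverse Lipschitz constant of this approximation on a thin flow box, in an integrated sense, by the total volume of the first $N$ backward images of the box. Around a nonperiodic orbit many consecutive images are disjoint, so this volume is a small multiple of $N$. Gr\"onwall's inequality then gives uniqueness.

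We use the elementary properties of $X$ and $\eta_u$ from~\cite[\S2]{Mas24} and the separation theorem of~\cite[\S7]{BI}. We do not use the constructions of branching foliations in these two papers. Several other ideas come from earlier work. Theorem~\ref{thm:unique} is in the spirit of the results of Pujals--Sambarino~\cite{PS} and Arroyo--Rodriguez Hertz~\cite{ARH} on dominated splittings without singularities, and the weighted maximum in Section~\ref{sec:estimate} is a variant of Pliss's hyperbolic times. Absorbing holonomy by blowing up leaves is a technique of Gabai~\cite{Gab92} and Li~\cite{Li}. The use of Bennequin's inequality to refill solid tori by meridian disks is due to Colin and Firmo~\cite{CF}.

One of the conditions defining prepared pairs is open but not dense in the smooth topology. We do not know whether Theorem~\ref{thm:unique} holds for generic pairs.

\section{Preparing a contact pair}

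\subsection{The setup}

Fix a positive pair, a smooth vector field $\upsilon$ positively transverse to it, and a volume form. Choose contact forms with
$$\alpha_\pm(\upsilon)>0,\qquad \alpha_+\wedge d\alpha_+=-\alpha_-\wedge d\alpha_-=\mathrm{dvol}.$$
Our $\alpha_-$ is the negative of the one in~\cite{Mas24}. Define $X$ by $\iota_X\mathrm{dvol}=\alpha_+\wedge\alpha_-$. Let $\phi_t$ be its flow and $\Delta=\{\xi_-=\xi_+\}$ its zero set. By~\cite[\S2]{Mas24}, there are smooth functions $g_\pm$ such that
\begin{equation}\label{eq:lie}
\mathcal L_X\alpha_\pm=g_\pm\alpha_\pm-\alpha_\mp,\qquad g_++g_-=\dv X.
\end{equation}
Moreover, as $t\to+\infty$, both $\xi^t_\pm=(\phi_t)_*\xi_\pm$ converge uniformly to a continuous, flow-invariant plane field $\eta=\eta_u$ containing $X$.

We need a quantitative form of this convergence. Put $f=\phi_{-1}$, and write $p_n=f^n(p)$. Integrating~\eqref{eq:lie} backward gives a smooth $2\times2$ matrix $B$ with \emph{positive} entries such that
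$$(f^n)^*\binom{\alpha_+}{\alpha_-}=B_n\binom{\alpha_+}{\alpha_-},\qquad B_n(p)=B(p_{n-1})\cdots B(p_0).$$
The determinant $J_n=\det B_n$ is the Jacobian of $f^n$. Let $S_n$ be the sum of the entries of $B_n$. Define smooth functions $A_n$, $R_n$, $\theta_n$ by
$$A_n=J_n/S_n,\qquad R_n=J_n/S_n^2,\qquad (1,1)B_n=S_n\cdot(1-\theta_n,\theta_n).$$
The symbols $\lesssim$ and $\asymp$ stand for inequality and equality up to positive factors bounded independently of the point and the indices.

\begin{lem}\label{lem:basic}
There is $c>0$ such that the following hold.
\begin{enumerate}
\item $S_{n+k}(p)\asymp S_n(p)S_k(p_n)$, and likewise for $A$ and $R$.
\item $R_n\lesssim e^{-cn}$. The $\theta_n$ converge to a function $\theta:M\to[0,1]$, with $|\theta-\theta_n|\lesssim e^{-cn}$, and $\eta=\ker\big((1-\theta)\alpha_++\theta\alpha_-\big)$.
\item $df^n$ has norm $\asymp S_n$ on $TM/\eta$, and Jacobian $\asymp A_n$ on $\eta$.
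\item If $p\in\Delta$, then $d_pX$ takes values in $\eta$ and $R_n(p)\asymp e^{-n\dv X(p)}$. In particular $\dv X(p)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
The entries of $B$ lie between two positive constants. Hence all entries of $B_n$ are $\asymp S_n$ for $n\geq1$, which gives item 1.

Normalize each row of $B_n$ to the form $(1-t,t)$. The two values of $t$ describe $\xi^n_\pm$. They bound an interval $I_n\ni\theta_n$ of length $\asymp R_n$. The rows of $B_{n+1}$ are combinations of those of $B_n$ with comparable positive weights. So $I_{n+1}$ is contained in $I_n$ and is shorter by a definite factor. This gives item 2.

The pullback of $(1-\theta)\alpha_++\theta\alpha_-$ by $f^n$ takes a value $\asymp S_n$ on $\upsilon$, which gives item 3. Finally, at $p\in\Delta$ we have $\alpha_\pm\circ d_pX=(\mathcal L_X\alpha_\pm)_p=(\iota_Xd\alpha_\pm)_p=0$. Thus $S_n(p)\asymp1$, and item 4 follows.
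\end{proof}

\subsection{Transversals and local integrability}

A \textbf{transversal} is a piecewise smooth curve positively transverse to $\eta$.

\begin{lem}[Compare~\cite{CF}]\label{lem:benn}
Let $W\subset M$ be an open set on which $\xi^n_\pm$ are tight for all large $n$. Then no closed transversal bounds an embedded disk in $W$.
\end{lem}

\begin{proof}
After rounding corners, such a curve is transverse to both $\xi^n_\pm$ for large $n$. These plane fields are close to each other and induce opposite orientations on $M$. So the two self-linking numbers, computed with the disk, are opposite. But both are at most $-1$, by the Bennequin--Eliashberg inequality~\cite{Eli}.
\end{proof}

A \textbf{box} is a chart $D\times(-1,1)$, with $D$ the open unit disk, in which $\partial_z$ is a positive multiple of $\upsilon$ and $\eta$ has slope at most $1/20$. Every point is the center of arbitrarily small boxes. A \textbf{plaque} is a $C^1$ graph over $D$ tangent to $\eta$. The next proposition needs no genericity assumption. Its last step follows~\cite[Appendix B]{Mas24}.

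\begin{prop}\label{prop:plaque}
In a box, let $W=D\times(-\frac14,\frac14)$, and let $q$ be a point with $|z(q)|<\frac1{20}$. The set of points that can be reached from $q$ by a transversal in $W$ is the region strictly above a plaque through $q$.
\end{prop}

\begin{proof}
Let $n$ be so large that $\xi=\xi^n_\pm$ has slope less than $1/10$. Lift the rays of $D$ to Legendrian curves starting on $\{0\}\times(-\frac12,\frac12)$. They sweep out an open set containing $W$, and they give coordinates on it in which $\xi=\ker(dz+G\,(x\,dy-y\,dx))$ with $G$ smooth. The contact condition says that $G\neq0$ and that $(x^2+y^2)|G|$ has positive derivative along open rays. Hence $(x,y,z)\mapsto(\sqrt{|G|}\,x,\sqrt{|G|}\,y,z)$ embeds $\xi$ into a standard contact structure on $\R^3$. So Lemma~\ref{lem:benn} applies to $W$.

Suppose that $W$ contains a closed transversal. Make its projection to $D$ generic. At a double point, follow the curve from the upper strand until it reaches the lower strand, and close it up by going vertically upward. The result is a closed transversal with fewer double points. Eventually the projection is simple and the curve is unknotted, a contradiction. So $W$ has no closed transversal.

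The set reached from $q$ is open. It contains the open cone of slope $1/20$ above $q$ and above each of its points. By the last paragraph, it misses the open cone below $q$. It is therefore the region strictly above the graph of a Lipschitz function $u$, and this graph contains $q$. If $u$ were differentiable at a point where its graph is not tangent to $\eta$, a short transversal would cross the graph downward there, which is impossible. So $du$ agrees almost everywhere with a continuous form. Thus $u$ is $C^1$ and its graph is a plaque.
\end{proof}

\subsection{Prepared pairs}

\begin{defn}\label{def:prep}
A positive pair is \textbf{prepared} if:
\begin{enumerate}
\item[(P1)] $\Delta$ is a link, tangent to $\xi_\pm$ at only finitely many points;
\item[(P2)] every closed orbit of $X$ is hyperbolic;
\item[(P3)] at each $p\in\Delta$, any negative eigenvalue $-b$ of $d_pX$ satisfies $b<\dv X(p)$.
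\end{enumerate}
\end{defn}

\begin{lem}\label{lem:prep}
Every positive pair can be joined to a prepared pair by a path of positive pairs which stays arbitrarily $C^0$-close to it.
\end{lem}

\begin{proof}
Condition (P1) is generic~\cite[\S2.3]{Mas24}. Away from $\Delta$, every small perturbation of the line field of $X$ comes from a small perturbation of the pair. So the usual proof of the Kupka--Smale theorem shows that (P2) is generic. Since (P3) is open, it is enough to achieve (P3).

Consider the zeros at which $dX|_\eta$ has eigenvalues $a>0>-b$. They form an embedded curve transverse to $\eta$, and (P3) reads $a>2b$ there. The set $\Delta'$ where (P3) fails is a compact subset of this curve.

Near $\Delta'$, choose positively oriented coordinates in which $\Delta$ is the $z$-axis, $\partial_z$ is positively transverse to $\xi_\pm$, and $\partial_x,\partial_y$ are eigenvectors for $a,-b$ along the axis. On a closed component, $(x,y)$ may be defined only up to a simultaneous change of sign. The construction below is invariant under that change.

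Rescale the forms so that $\alpha_\pm(\partial_z)=1$, and write $\alpha_+-\alpha_-=X_1\,dy-X_2\,dx$. Then $(X_1,X_2)$ is a positive multiple of the horizontal part of $X$. After multiplying $a$ and $b$ by a common positive function,
$$X_1=a(z)x+O(x^2+y^2),\qquad X_2=-b(z)y+O(x^2+y^2).$$
Fix a tube so thin that $\{X_2=0\}$ is a graph $y=O(x^2)$ on which $X_1$ has the sign of $x$. Let $\chi(y,z)\geq0$ be a cutoff function, even in $y$ and equal to $1$ near $\Delta'$. Given $K,\epsilon>0$, choose an odd function $h(x)$ of small support with
$$xh(x)\geq0,\qquad h'(0)=K,\qquad h'\geq-\epsilon,\qquad |h|\leq\epsilon.$$
We take the supports so that $\chi h$ is supported in the tube.

For $0\leq s\leq1$, put $\alpha^s=\alpha_++s\chi h\,dy$. Then
$$\alpha^s\wedge d\alpha^s=\alpha_+\wedge d\alpha_++s\chi h'\,dx\wedge dy\wedge dz+O(\epsilon),$$
uniformly in $K$. For small $\epsilon$, the pairs $(\xi_-,\ker\alpha^s)$ thus form a $C^0$-small path of positive pairs. The function $X_1$ is replaced by $X_1+s\chi h$, so no new zero appears. At $s=1$, the number $a$ is replaced by $a+K\chi$ and $b$ is unchanged. Hence (P3) holds for large $K$.
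\end{proof}

\section{Unique integrability}

In this section the pair is prepared.

\subsection{Growth along the plane field}

Put $E_n=R_n\,\|df^n|_\eta\|$.

\begin{lem}\label{lem:bunch}
There are $\kappa\in(0,c/2]$ and a finite union $\Lambda_0$ of attracting closed orbits with the following property. For every compact set $V\subset M\setminus\Lambda_0$ there is $C_V$ such that
$$E_j(p_k)\leq C_V\,e^{-2\kappa j}\qquad\text{for all } p\in V\text{ and } j,k\geq0.$$
\end{lem}

\begin{proof}
Let $Y$ be the complement of the basins of all attracting closed orbits. It is compact and invariant. We claim that $E_n$ has negative exponential growth rate for every ergodic measure $\mu$ of the flow on $Y$.

If $\mu$ is carried by a zero of $X$, this follows from (P3) and Lemma~\ref{lem:basic}(4). Otherwise, the Lyapunov exponents of the flow are $0$ and $\lambda_u$ on $\eta$, and $\lambda_s$ on $TM/\eta$. Here $\lambda_s\leq\lambda_u-c$, by Lemma~\ref{lem:basic}. A nonsingular ergodic measure whose exponents transverse to the flow are all negative is carried by an attracting closed orbit. This is a standard consequence of Pesin's stable manifold theorem and recurrence; see~\cite{Rue,Ara}. So $\lambda_u\geq0$. Then $\|df^n|_\eta\|$ grows subexponentially, which proves the claim.

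For a suitable constant $C_0$, the sequence $\log(C_0E_n)$ is continuous and subadditive. Its growth rate is constant along flow lines, so it is negative for every $f$-invariant probability measure on $Y$. By the semi-uniform subadditive ergodic theorem~\cite{SS}, the sequence then tends to $-\infty$ uniformly on $Y$. Choose an integer $T$ and an open set $O\supset Y$ with $C_0E_T<1/2$ on $O$.

Finitely many basins cover the compact set $M\setminus O$. Let $\Lambda_0$ be the union of the corresponding orbits. If $V$ is compact and disjoint from $\Lambda_0$, then $\phi_n(M\setminus O)$ misses $V$ for all large $n$. In other words, $f^n(V)\subset O$ for all large $n$. The estimate follows by submultiplicativity, with $2\kappa=\min(c,T^{-1}\log2)$.
\end{proof}

\subsection{The volume estimate}\label{sec:estimate}

Define the Lipschitz functions
$$\bar A_n=\max_{0\leq k\leq n}e^{-\kappa(n-k)}A_k.$$
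They bound the derivatives of the $\theta_n$, and their own derivatives are bounded by Jacobians.

\begin{lem}\label{lem:deriv}
On a compact set $V\subset M\setminus\Lambda_0$, with constants depending on $V$,
$$|d(\theta_{n+1}-\theta_n)|\lesssim\bar A_n,\qquad |d\bar A_n|\lesssim\sum_{k\leq n}e^{-\kappa(n-k)}J_k.$$
The second inequality holds almost everywhere along every smooth curve in $V$.
\end{lem}

\begin{proof}
Let $D_n=\|df^n\|$. The map $df$ is block triangular in the splitting $TM=\eta\oplus\R\upsilon$. Hence
$$D_n(p)\lesssim\sum_{k\leq n}S_k(p)\,\|df^{n-k}|_{\eta(p_k)}\|.$$
Multiply by $R_n(p)\asymp R_k(p)R_{n-k}(p_k)$, and use $R_kS_k=A_k$ and Lemma~\ref{lem:bunch}. This gives $R_nD_n\lesssim\sum_{k\leq n}e^{-2\kappa(n-k)}A_k$. Since $R_n\lesssim e^{-2\kappa(n-j)}R_j$ for $j\leq n$, we obtain
\begin{equation}\label{eq:key}
R_n\sum_{j\leq n}D_j\ \lesssim\ \sum_{k\leq n}(n-k+1)\,e^{-2\kappa(n-k)}A_k\ \lesssim\ \bar A_n.
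\end{equation}

Both $J_n$ and $S_n$ are sums of products $h_0(p_0)\cdots h_{n-1}(p_{n-1})$, where the $h_j$ belong to a fixed finite set of positive smooth functions. Therefore
$$|d\log J_n|+|d\log S_n|\lesssim\sum_{j<n}D_j.$$
Taking the determinant of the two rows $(1,1)B_n$ and $(1,1)B_{n+1}$ gives
$$\theta_{n+1}-\theta_n=\frac{(\beta\circ f^n)\,J_n}{S_nS_{n+1}},$$
where $\beta$ is the determinant of the rows $(1,1)$ and $(1,1)B$. So $|d(\theta_{n+1}-\theta_n)|\lesssim R_n\sum_{j\leq n}D_j$, and~\eqref{eq:key} gives the first inequality.

Suppose that the index $k$ realizes the maximum defining $\bar A_n(p)$. Then $\bar A_k(p)=A_k(p)$. At such a point, \eqref{eq:key} gives
$$|dA_k|\ \lesssim\ A_k\sum_{j\leq k}D_j\ =\ S_kR_k\sum_{j\leq k}D_j\ \lesssim\ S_kA_k\ =\ J_k.$$
Almost everywhere along a curve, the derivative of a maximum of finitely many smooth functions is the derivative of one that realizes it. This gives the second inequality.
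\end{proof}

By a \textbf{flow box} we mean a chart $V=[-1,1]^3$ such that:
\begin{itemize}
\item $X$ is a constant multiple of $\partial_y$, and orbits cross $V$ in time less than $1$;
\item $\alpha_\pm(\partial_z)>0$;
\item $\eta=\ker(dz-F\,dx)$ with $|F|<1$.
\end{itemize}
Every point outside $\Delta$ is the center of arbitrarily small flow boxes. By invariance, $F=F(x,z)$ does not depend on $y$. A surface tangent to $\eta$ is locally the product of a $y$-interval with the graph of a solution of
\begin{equation}\label{eq:ode}
z'=F(x,z).
\end{equation}

\begin{prop}\label{prop:crit}
For each flow box $V\subset M\setminus\Lambda_0$ there is $\delta>0$ with the following property. Let $\sigma$ be an orbit segment crossing the interior of $V$ from $y=-1$ to $y=1$. If $\sigma$ has a neighborhood $W$ with
$$\limsup_{N\to\infty}\frac1N\sum_{n<N}\vol(f^nW)<\delta,$$
then $\eta$ is uniquely integrable along $\sigma$.
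\end{prop}

\begin{proof}
Translate the coordinates so that $\sigma=\{x=z=0\}$. Fix $r$ so that $V_r=\{|x|,|z|\leq r,\ |y|\leq1\}$ lies in $V\cap W$. Below, $C$ denotes constants that depend on $V$ but not on $\sigma$, $r$ or $N$. The constants $C_r$ may also depend on $r$.

Write $\ker((1-\theta_N)\alpha_++\theta_N\alpha_-)=\ker(dz-F_N\,dx)$, where $F_N=F_N(x,y,z)$. By Lemmas~\ref{lem:basic} and~\ref{lem:deriv},
$$|F-F_N|\leq Ce^{-cN},\qquad |\partial_zF_N|\leq C\Big(1+\sum_{n<N}\bar A_n\Big).$$
On each vertical segment of $V_r$,
\begin{equation}\label{eq:sob}
\max_z\bar A_n\leq\frac1{2r}\int\bar A_n\,dz+\int|\partial_z\bar A_n|\,dz.
\end{equation}
Since $A_k=\sqrt{R_kJ_k}$ and $\int_MJ_k=\vol(M)$, we have $\int_MA_k\lesssim e^{-ck/2}$. Hence $\sum_n\int_M\bar A_n<\infty$. Also $\int_{V_r}J_k\,\mathrm{dvol}\leq\vol(f^kW)$. Put
$$L_N(x)=\frac12\int_{-1}^1\max_{|z|\leq r}|\partial_zF_N(x,y,z)|\,dy.$$
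Integrate~\eqref{eq:sob} in $(x,y)$, sum over $n<N$, and apply the second inequality of Lemma~\ref{lem:deriv}. We get
\begin{equation}\label{eq:LN}
\int_{-r}^rL_N\,dx\leq C_r+C_1\sum_{k<N}\vol(f^kW),
\end{equation}
where $C_1$ depends only on $V$. Set $\delta=c/(2C_1)$.

Two solutions of~\eqref{eq:ode} through $(0,0)$ stay in $|z|\leq r$ for $|x|\leq r$. Let $w$ be their difference. Comparing $F$ with $F_N(\cdot,y,\cdot)$ and averaging over $y$ gives $|w'|\leq Ce^{-cN}+L_N|w|$. By Gr\"onwall's inequality and~\eqref{eq:LN}, we have $|w|\leq C_r\,e^{-cN}e^{cN/2}$ for all large $N$. So $w=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unique}}

Unique integrability at a point implies unique integrability along its orbit. We treat the four kinds of orbits in turn.

\paragraph{Case 1: nonsingular, nonperiodic orbits.}
Take a flow box disjoint from $\Lambda_0$ and centered on the orbit, with central segment $\sigma$. The segments $f^k\sigma$, $k\geq0$, are pairwise disjoint. So for every $m$, the segment $\sigma$ has a neighborhood $W$ such that $W,fW,\dots,f^{m-1}W$ are disjoint. Any $m$ consecutive images of $W$ then have total volume at most $\vol(M)$. Proposition~\ref{prop:crit} applies as soon as $\vol(M)/m<\delta$.

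\paragraph{Case 2: nonattracting closed orbits.}
The return map has multipliers $0<\mu_s<\mu_u$, and $\eta$ gives the eigendirection of $\mu_u$. By (P2), $\mu_u>1$. In a cross-section, consider a short arc through the fixed point and tangent to $\eta$. Under the inverse return map it shrinks at a rate arbitrarily close to $\mu_u^{-1}$. So it lies in the one-dimensional strong unstable manifold, and its germ is unique.

\paragraph{Case 3: attracting closed orbits.}
Remove the basins of the components of $\Lambda_0$ from $\{\dv X\leq0\}$. What remains is a compact set disjoint from $\Delta\cup\Lambda_0$. Every attracting closed orbit outside $\Lambda_0$ meets this set, because $\dv X$ has negative integral along it.

Cover the set by the interiors of finitely many flow boxes disjoint from $\Lambda_0$, and let $\delta$ be the least of their constants. If the basin of the orbit has volume less than $\delta$, then Proposition~\ref{prop:crit} applies with $W$ equal to this basin. The basins are disjoint, so only finitely many have volume at least $\delta$. Let $\Lambda$ be the union of $\Lambda_0$ with the corresponding orbits.

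\paragraph{Case 4: zeros of $X$.}
Work in a box disjoint from $\Lambda$ and centered at a zero. Let $u_1,u_2$ be functions on a disk around $0$ which vanish at $0$ and whose graphs are tangent to $\eta$. By (P1), the set $\Sigma$ over which the graph of $u_1$ meets $\Delta$ is closed and countable. Its complement is therefore connected and dense. By Cases 1--3, the set $\{u_1=u_2\}$ is open and closed in this complement. So it suffices to find one point outside $\Sigma$ where $w=u_2-u_1$ vanishes.

Let $X'$ be the projection to the disk of the restriction of $X$ to the graph of $u_1$. It is a $C^1$ vector field whose linearization at $0$ has positive trace. Hence it has a nonconstant orbit that converges exponentially to $0$ in backward time. This backward orbit has finite length and misses $\Sigma$.

Write $\xi_\pm=\ker(dz-\omega_\pm)$, with $\omega_\pm$ horizontal. At height $u_1$, both $\omega_\pm(X')$ equal $du_1(X')$. At height $u_2$, a convex combination of the $\omega_\pm$ equals $du_2$. Since the $\omega_\pm$ are smooth, $|dw(X')|\leq C|w||X'|$. By Gr\"onwall's inequality in arc length, $w$ vanishes along the backward orbit, as required.

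\medskip

Thus, in a box disjoint from $\Lambda$, two plaques are equal or disjoint. By Proposition~\ref{prop:plaque} they fill a neighborhood of the center, and by Arzel\`a--Ascoli they depend continuously on their height over $0$. They form a foliation chart. \qed

\section{Matching leaves along the link}

We keep the prepared pair. Let $\F$ be the foliation of $M\setminus\Lambda$ given by Theorem~\ref{thm:unique}.

\subsection{The exterior of the link}\label{sec:ext}

Let $\gamma$ be a component of $\Lambda$, and take a flow box which meets $\Lambda$ exactly in the $y$-axis, an arc of $\gamma$. Solutions of~\eqref{eq:ode} are locally unique except possibly at the origin. Let $I^\pm_\gamma$ be the set of germs of solutions on $\pm x\geq0$ with $z(0)=0$. Ordered by height, each of these two sets is a compact interval, possibly a point. The return map of $\gamma$ acts on them by increasing homeomorphisms $g^\pm_\gamma$.

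Choose disjoint tubular neighborhoods $U_\gamma$ such that each orbit meeting $U_\gamma\setminus\gamma$ crosses $\partial U_\gamma$ once, transversely, and converges to $\gamma$. Let $M_0$ be the complement of their interiors. The restriction $\F_0=\F|_{M_0}$ is transverse to $\partial M_0$.

\begin{lem}\label{lem:ext}
\leavevmode
\begin{enumerate}
\item The foliation induced on $\partial U_\gamma$ has a noncompact leaf, and it has a closed transversal isotopic to $\gamma$. Its closed leaves are all isotopic to $\gamma$ in $U_\gamma$.
\item No leaf of $\F_0$ is a compact disk or a sphere.
\end{enumerate}
\end{lem}

\begin{proof}
The highest element of $I^+_\gamma$ is fixed by the return map. Its saturation by the flow meets $\partial U_\gamma$ in a closed leaf isotopic to $\gamma$. All other closed leaves are parallel to this one. One half of the strong stable manifold of $\gamma$ meets $\partial U_\gamma$ in a closed transversal, disjoint from that leaf and hence parallel to it. The closed leaves have zero intersection number with this transversal, so the leaves that meet it are noncompact.

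Suppose that $\F_0$ has a disk or sphere leaf. By Reeb stability, all leaves of its double are spheres. Item 1 then forces $\Lambda=\varnothing$, so $M$ is foliated by spheres, each invariant under $f$.

Fix a leaf $L$. As $p$ approaches $L$, the ratio $d(f(p),L)/d(p,L)$ is asymptotic to the norm of $d_pf$ on $TM/\eta$. On a leaf $L'\neq L$, the function $d(\cdot,L)$ lies between two positive constants. Taking $L'$ close enough to $L$ and multiplying along orbits, we find $S_n\lesssim e^{cn/2}$ on $L'$. Then $A_n=R_nS_n$ tends uniformly to $0$ on $L'$. So the area of $f^n(L')=L'$ tends to $0$, which is absurd.
\end{proof}

Disks bounded by closed orbits are the possible obstruction that the hypotheses in~\cite{Mas24} serve to exclude. The lemma rules them out along $\Lambda$, with no tightness assumption.

\subsection{Generic holonomy}

If $g^-_\gamma$ and $g^+_\gamma$ were conjugate, we could glue the leaves across $\gamma$. We will blow up leaves until both maps lie in one fixed conjugacy class.

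Let $g$ be an increasing homeomorphism of a compact interval. A \textbf{gap} of $g$ is a component of the complement of its fixed set. The sign of a gap is the sign of $g-\mathrm{id}$ on it. We call $g$ \textbf{generic} if the union of its gaps is dense, and there are gaps of both signs between any two gaps, below any gap, and above any gap. Any two generic homeomorphisms are conjugate by an increasing homeomorphism, by the back-and-forth method. They form a comeagre subset of the Polish group $\mathrm{Homeo}_+[0,1]$ (see~\cite{KeR}), and this subset is invariant under inversion.

\begin{lem}\label{lem:rep}
Let $H$ be a connected oriented surface with nonempty boundary, not a compact disk. There is a homomorphism $\pi_1(H)\to\mathrm{Homeo}_+[0,1]$ sending every boundary circle to a generic element.
\end{lem}

\begin{proof}
The group $\pi_1(H)$ is free of at most countable rank. If $H$ is noncompact, or has at least two boundary circles, then each boundary circle belongs to some free basis. Each circle thus imposes a comeagre condition on the homomorphism, and Baire's theorem applies.

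Otherwise $H$ is compact, with positive genus and one boundary circle, and we need a generic commutator. By Baire's theorem there are $g,h$ such that $g$, $h$ and $gh$ are generic. Since $h$ is conjugate to $g^{-1}$, the element $gh$ is a commutator.
\end{proof}

\begin{lem}\label{lem:blow}
Let $g$ be an increasing homeomorphism of a compact interval $I$, possibly a point. Let $\mathcal D\subset I$ be a countable invariant set which contains the endpoints of $I$, the endpoints of all gaps, and a dense subset of the fixed set. Replace each point of $\mathcal D$ by an interval, and lift $g$ to an increasing homeomorphism $\hat g$. If $\hat g$ is generic on each interval inserted at a fixed point, then $\hat g$ is generic.
\end{lem}

\begin{proof}
The gaps of $\hat g$ are the preimages of the gaps of $g$, together with the gaps in the intervals inserted at fixed points. Their union is dense, because $\mathcal D$ contains a dense subset of the fixed set. Inside an inserted interval, each gap is accumulated on both sides by gaps of both signs. The same holds for the preimage of a gap of $g$, since both of its endpoints were blown up. This implies the remaining conditions.
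\end{proof}

\subsection{Proof of Theorem~\ref{thm:approx}}

A \textbf{branching foliation} tangent to $\eta$ is a family of complete $C^1$ immersed surfaces without boundary, tangent to $\eta$, which cover $M$ and have no topological crossings. We use the following result, as stated in~\cite[\S6]{Mas24}.

\begin{thm}[{\cite[Lemma 7.1 and Theorem 7.2]{BI}}]\label{thm:BI}
If a continuous cooriented plane field $\eta$ is tangent to a branching foliation, then it can be $C^0$-approximated by $C^0$-foliations, every leaf of which admits a $C^1$ immersion into $M$ tangent to $\eta$.
\end{thm}

First assume that the pair is prepared. Complete each leaf of $\F$ by adding a boundary arc to each half-plaque that ends on $\Lambda$. We call the resulting immersed surfaces \textbf{sheets}. Their boundary points over $\gamma$, on the side $\pm$, form a flat bundle over $\gamma$ with fiber $I^\pm_\gamma$ and monodromy $g^\pm_\gamma$. Boundary circles correspond to fixed points of the monodromy. A leaf of $\F$ is obtained from a leaf of $\F_0$ by adding an open collar. So no sheet is a compact disk, by Lemma~\ref{lem:ext}.

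Choose countably many sheets with nonempty boundary whose traces on each $I^\pm_\gamma$ form a set $\mathcal D$ as in Lemma~\ref{lem:blow}. For each chosen sheet $H$, take the flat $[0,1]$-bundle over $H$ given by Lemma~\ref{lem:rep}. Replace $H$ by the family of all leaves of this bundle, immersed in $M$ through $H$.

The boundary points of the new family form two flat interval bundles over each $\gamma$. Both have generic monodromy, by Lemma~\ref{lem:blow}. Choose an order-preserving isomorphism between these flat bundles, and use it to glue the surfaces along their boundaries.

The glued surfaces have no boundary, are $C^1$ and tangent to $\eta$, and cover $M$. Each of their points lies in the middle of a plaque of uniform size, so they are complete. The points of these surfaces lying over a given point of $M$ are totally ordered, using the fibers of the bundles. This order is preserved along paths common to two surfaces. If one point precedes another, then the first surface lies locally weakly below the second. At points of $\Lambda$ this holds because the gluing preserves the order. Hence there are no topological crossings, and Theorem~\ref{thm:BI} applies.

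Suppose that an approximating foliation has a sphere leaf. Then there is an immersed sphere tangent to $\eta$, in which the preimage of $\Lambda$ is a finite union of circles. If there are none, the sphere covers a sphere leaf of $\F$. This leaf is compact and invariant, so it lies in $M_0$. Otherwise, an innermost disk covers a sheet, which is then a compact disk. Both possibilities contradict Lemma~\ref{lem:ext}.

Now take any positive pair. For large $n$, both $\xi^n_\pm$ are close to $\eta_u$. By Lemma~\ref{lem:prep}, some prepared pair is close to $(\xi^n_-,\xi^n_+)$. Its unstable plane field is defined by a convex combination of its two contact forms, so it too is close to $\eta_u$. The prepared case finishes the proof. \qed

\section{Tight contact pairs}

We now assume that the pair is tight. By Lemma~\ref{lem:prep} and Gray's theorem, we may also assume that it is prepared. In this section we work with topological foliations and locally flat submanifolds, and transversality is meant topologically. This is enough, since every topological foliation of $M$ is isotopic to a $C^0$-foliation~\cite{Cal01}.

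\begin{lem}\label{lem:unknot}
No closed curve topologically transverse to $\F$ is an unknot in $M$.
\end{lem}

\begin{proof}
An embedded closed transversal has a neighborhood $D^2\times S^1$ foliated by disks. Cut the curve into short arcs, each lying near the center of a box inside this neighborhood. Each arc ends above the unique plaque through its initial point. By Proposition~\ref{prop:plaque}, it can be replaced by a piecewise smooth transversal in its box. The new closed curve is a section of $D^2\times S^1\to S^1$, so it has the same knot type. Now apply Lemma~\ref{lem:benn} with $W=M$.
\end{proof}

\subsection{Cutting out annuli and tori}

\begin{lem}\label{lem:cut}
Either $\F$ is a fibration of $M$ by tori, or $M=P\cup Q$ for compact submanifolds $P$ and $Q\subset M_0$, possibly empty, with the following properties.
\begin{enumerate}
\item $P\cap Q=\partial P=\partial Q$ is a union of tori transverse to $\F$.
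\item Each component of $P$ is either $T^2\times[0,1]$, or a circle bundle over a compact surface whose fiber is not an unknot in $M$.
\item A compact leaf of $\F|_Q$ that meets no closed transversal in $Q$ has negative Euler characteristic.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal K$ be the union of the compact leaves of $\F_0$ that are annuli or tori. Apply Haefliger's theorem on compact leaves~\cite[\S6.1]{CC} to the double of $\F_0$. It shows that $\mathcal K$ is compact, and that the leaves of $\mathcal K$ close to a given one are parallel copies of it.

If $\mathcal K=M_0$, then $\Lambda=\varnothing$ by Lemma~\ref{lem:ext}, and $\F$ is a fibration by tori. Otherwise $\mathcal K$ is contained in finitely many disjoint \emph{packets}. Each packet is a single leaf of $\mathcal K$, or a product $L\times[0,1]$ between two such leaves.

Let $L$ be an outermost leaf of a packet, and consider its holonomy on a side facing away from the packet. This holonomy has no common fixed point $t>0$ near $0$, since such a point would give another leaf of $\mathcal K$. If $L$ is an annulus, its generator therefore has no fixed point near $0$ other than $0$.

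Suppose that $L$ is a torus, with commuting generators $g$ and $h$, and that $g$ fixes a small $t>0$. After possibly inverting $h$, the points $h^n(t)$ decrease. They are fixed by $g$, so their limit is a common fixed point and must be $0$. Then $h$ has no fixed point in $(0,t]$.

In all cases, $L$ is fibered by circles whose holonomy on this side is contracting. Each of these circles can be pushed off $L$ to a closed transversal, uniquely up to isotopy through such push-offs. So $L$ can be pushed off to a nearby parallel surface $L'$ fibered by closed transversals, with $\partial L'\subset\partial M_0$.

Enlarge the packets up to the surfaces $L'$. Let $P$ be the union of the enlarged packets and the $U_\gamma$, and let $Q$ be the closure of its complement. The corners of $\partial Q$ lie along closed transversals, so $\partial Q$ is transverse to $\F$.

The toral packets give components $T^2\times[0,1]$ of $P$. The annular packets are attached to the $U_\gamma$ along annuli whose cores are longitudes, by Lemma~\ref{lem:ext}. So the other components of $P$ are circle bundles having components of $\Lambda$ as fibers. These are not unknots, by Lemmas~\ref{lem:ext} and~\ref{lem:unknot}. This proves items 1 and 2.

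A leaf as in item 3 misses every $L'$. It is therefore a compact leaf of $\F_0$ outside $\mathcal K$. By Lemma~\ref{lem:ext} it is not a disk or a sphere.
\end{proof}

\subsection{Filling solid tori}

\begin{prop}\label{prop:fill}
Let $Z$ be a component of $Q$. Let $\widehat Z\subset M$ be the union of $Z$ with some disjoint solid tori, each meeting $Z$ exactly in its boundary, a component of $\partial Z$. Then $\widehat Z$ carries a foliation transverse to its boundary whose double is Reebless.
\end{prop}

When $\widehat Z$ is closed, its double means two disjoint copies of it.

\begin{proof}
\emph{Step 1: the boundary foliations.}
Let $N$ be one of the solid tori. By Kneser's classification~\cite[Chapter I]{HH}, the foliation induced on $\partial N$ is of one of two types.
\begin{enumerate}
\item[(a)] It is the suspension of a circle homeomorphism.
\item[(b)] It has Reeb annuli $\mathcal R_1,\dots,\mathcal R_{2k}$ in cyclic order, with $k\geq1$. The region $\Sigma_i$ between $\mathcal R_i$ and $\mathcal R_{i+1}$ is the suspension of an increasing homeomorphism of a compact interval, possibly a point.
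\end{enumerate}

In type (a), every slope other than the asymptotic slope of the leaves is represented by an embedded closed transversal. So is the asymptotic slope, if it is rational and some leaf is not closed: take the core of a spiraling annulus. By Lemma~\ref{lem:unknot}, all leaves are therefore meridians. We fill each solid torus of type (a) by meridian disks, and call the resulting foliated manifold $Z'$.

In type (b), the core of a Reeb annulus is a closed transversal. By Lemma~\ref{lem:unknot}, the closed leaves are \emph{not} meridians.

\smallskip
\emph{Step 2: blowing up.}
If there is a solid torus of type (b), then $Z'$ has noncompact leaves. By Reeb stability it has no disk leaf. Recall that one can blow up any countable set of leaves and insert prescribed flat interval bundles over them (Denjoy blow-up; see~\cite{Gab92} and~\cite[\S7]{KR19}). By Lemmas~\ref{lem:rep} and~\ref{lem:blow}, we can do this so that every $\Sigma_i$, on every torus of type (b), has generic holonomy. The Reeb annuli remain Reeb annuli, and closed transversals lift to closed transversals.

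\smallskip
\emph{Step 3: filling a solid torus of type (b).}
Orient the core of $N$. In each $\Sigma_i$, choose a spiraling annulus $G_i$ corresponding to a gap. Choose the sign of the gap so that the core of $G_i$, oriented as a positive transversal, is homotopic to a positive multiple of the core of $N$. The two annuli into which $G_i$ separates $\Sigma_i$ still have generic holonomy.

Each $\mathcal R_i$ is now flanked by two annuli with conjugate holonomies. Their coorientations both point toward $\mathcal R_i$, or both point away from it. Join these two annuli by a band $(\text{annulus})\times[0,1]\subset N$ running parallel to $\mathcal R_i$, and give the band the product foliation.

The complement of the bands consists of $2k+1$ solid tori. For each $i$, one of them is bounded by $\mathcal R_i$ and one annular leaf. The remaining one is bounded by the $G_i$ and by $2k$ annular leaves, which are cooriented alternately inward and outward. None of these annuli is meridional.

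Foliate each of these solid tori by meridian disks, and spin the disks along the annular leaves, in the direction compatible with the coorientations. On $\mathcal R_i$ this induces a Reeb annulus. On $G_i$ it induces a spiraling annulus, because the adjacent coorientations alternate. Such a foliation of an annulus is determined up to isotopy by the coorientations of its boundary leaves and the direction of its transverse core. So the induced foliations match the given ones once the meridian disks are suitably cooriented. In the last solid torus, one coorientation works for all the $G_i$, by their choice.

This extends the foliation over $N$. All compact leaves of the extension inside $N$ are annuli.

\smallskip
\emph{Step 4: there is no Reeb component.}
Suppose that a torus leaf $L$ of the double bounds a Reeb component. Then $L$ meets no closed transversal. In particular, it misses the solid tori of type (a). It meets those of type (b) in annuli, and it is not contained in one of them. Each remaining piece of $L$ finitely covers a compact leaf of $\F|_Z$ that meets no closed transversal in $Z$. By Lemma~\ref{lem:cut}(3), $\chi(L)<0$, a contradiction.
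\end{proof}

\subsection{Toroidal and Seifert fibered manifolds}

The next two lemmas follow from known results.

\begin{lem}\label{lem:toroidal}
If $M$ is irreducible and contains an incompressible torus, then it carries a Reebless foliation.
\end{lem}

\begin{proof}
Gabai~\cite[Theorem 5.5]{Gab83} proved the following. A compact irreducible oriented $3$-manifold $Y$, whose boundary is a possibly empty union of tori and with $H_2(Y,\partial Y)\neq0$, has a taut foliation transverse to $\partial Y$ with no Reeb annulus on $\partial Y$. Apply this to each component of $M$ cut along the torus. Spin the leaves along the boundary so that it becomes a leaf with the required coorientation, and reglue. The torus is then an incompressible leaf, and every other leaf meets a closed transversal.
\end{proof}

\begin{lem}\label{lem:seifert}
Theorem~\ref{thm:reebless} holds if $M$ is Seifert fibered.
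\end{lem}

\begin{proof}
Suppose that $M$ has no Reebless foliation. Then $M\neq S^1\times S^2$. By Lemma~\ref{lem:toroidal} and Gabai's theorem, $M$ is either $\R P^3\#\R P^3$, or a rational homology sphere fibered over $S^2$ with at most three singular fibers. The first is an $L$-space. So is the second, since it has no taut foliation~\cite[Theorem 1.1]{LS}.

On these $L$-spaces, with either orientation, every tight contact structure has nonzero contact class in $\widehat{HF}$. With three singular fibers this is a theorem of Matkovi\v{c}~\cite{Mat}, which completes the earlier classifications cited there. On $S^3$, lens spaces and $\R P^3\#\R P^3$, tight structures are Stein fillable, by~\cite{Eli,Gir00,Hon} and the connected sum decomposition. Their contact classes are then nonzero~\cite{OS}.

The plane fields $\xi_\pm$ are homotopic. Let $\vartheta$ be their Gompf invariant, normalized to be $-2$ for the standard $S^3$. It changes sign with the orientation of $M$~\cite[Theorem 4.5]{Gom}. Let $d$ be the correction term of $M$ in their Spin$^c$ structure. The contact class of $\xi_+$ lies in $\widehat{HF}(-M)$, in degree $-(\vartheta+2)/4$. That of $\xi_-$ lies in $\widehat{HF}(M)$, in degree $-(-\vartheta+2)/4$~\cite{OS}. Since $M$ is an $L$-space and both classes are nonzero, these degrees are $-d$ and $d$. Adding them gives $-1=0$.
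\end{proof}

\subsection{Proof of Theorem~\ref{thm:reebless}}

A fibration by tori is Reebless, so assume that $M=P\cup Q$ as in Lemma~\ref{lem:cut}. Consider the families of pairwise disjoint solid tori in $M$, each bounded by a component of $\partial Q$. There are finitely many, including the empty family. Choose one, $N_1,\dots,N_m$, whose union is maximal under inclusion.

For each component $Z$ of $P$ or $Q$ that is not contained in any $N_i$, let $\widehat Z$ be the union of $Z$ with the adjacent $N_i$. These manifolds decompose $M$ along tori. By maximality, none of them is a solid torus.

Suppose that $Z\subset P$. Then $\widehat Z$ is Seifert fibered. This is clear for $Z=T^2\times[0,1]$. For a circle bundle, the fiber is not an unknot, so it is not the meridian of any $N_i$, and the fibration extends. If $\widehat Z=M$, we conclude by Lemma~\ref{lem:seifert}. Otherwise $\widehat Z$ has boundary, so it is irreducible.

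Suppose that $Z\subset Q$. If $\widehat Z=M$, we conclude by Proposition~\ref{prop:fill}. Otherwise, apply Novikov's theorem (see~\cite{Sol,Cal07}) to the Reebless foliation of the double of $\widehat Z$. Either all of its leaves are spheres, or the double has $\pi_2=0$. In the first case $\widehat Z$ is foliated by disks and is a solid torus, which we have excluded. In the second case $\pi_2(\widehat Z)=0$, since $\widehat Z$ is a retract of its double. So $\widehat Z$ is irreducible.

We are left with the case in which every $\widehat Z$ is irreducible, has nonempty toral boundary, and is not a solid torus. These boundaries are then incompressible. Hence $M$ is irreducible and contains an incompressible torus, and Lemma~\ref{lem:toroidal} applies.

The last assertion of Theorem~\ref{thm:reebless} follows from Novikov's theorem. \qed

\section{A tight pair with an unavoidable Reeb component}

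\subsection{The construction}

Let $\pi:M\to T^2=\R^2/(2\pi\Z)^2$ be a principal circle bundle, with connection form $\omega$ and curvature $\Theta$. Let $\Omega=dx_1\wedge dx_2$, and orient the fibers so that $\Omega\wedge\omega>0$. Put
$$\varphi=-2\cos x_1-\cos x_2,\qquad v=\nabla\varphi,\qquad b_0=-\varphi.$$
For functions $a,b$ on $T^2$, the form $\alpha=d\varphi+b\,\omega+a\,\iota_v\Omega$ satisfies
\begin{equation}\label{eq:ex}
\alpha\wedge d\alpha=\big(\mathcal E_b(a)\,\Omega+d\varphi\wedge db+b^2\Theta\big)\wedge\omega,\qquad \mathcal E_b(a)=b\dv(av)-a\,db(v).
\end{equation}
Note that $\mathcal E_{b_0}(1)=\varphi^2+|v|^2>0$.

The set $\{b_0>0\}$ is an essential annulus around the circle $x_1=0$, and $v$ points out of it. Two of the orbits leaving the minimum $o=(0,0)$ converge to the saddle $(0,\pi)$. All the others enter $\{b_0<0\}$. The two arcs $\{|x_1|\leq\pi/2,\ x_2=\pm\pi/2\}$ cross the annulus transversely to $v$. Their midpoints lie on the two exceptional orbits.

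Along each arc, push a thin finger of the region $\{b_0<0\}$ from one end, past the midpoint, stopping before the other end. This modifies $b_0$ inside a flow box of $v$ around the arc, and gives a function $b$ having $0$ as a regular value.

The finger can be drawn so that it creates exactly two tangencies between $\{b=0\}$ and $v$, both quadratic. One is at its tip, and the other is on one side of its base. At both, $b$ increases in the direction in which the finger points. So $d\varphi\wedge db$ has the same sign at both, and this sign is reversed if the finger starts from the other end of the arc. Choosing the ends accordingly, we get two functions $b_\pm$ such that:
\begin{enumerate}
\item $\{b_\pm=0\}$ consists of two essential circles;
\item $\pm\,d\varphi\wedge db_\pm>0$ wherever $v$ is tangent to $\{b_\pm=0\}$;
\item every orbit of $v$ leaving $o$ meets $\{b_+<0\}\cap\{b_-<0\}$.
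\end{enumerate}

\begin{lem}
There are functions $a_\pm$ with $\mathcal E_{b_\pm}(a_\pm)\geq0$, such that equality holds only at points where $b_\pm=0$ and $\pm\,d\varphi\wedge db_\pm>0$.
\end{lem}

\begin{proof}
Write $b=b_\pm$, and take $a=1$ outside the two flow boxes. In one of them, choose coordinates with $v=\partial_r$ and $\Omega=\varrho\,dr\wedge dx$, where $\varrho>0$. If $a=bh/\varrho$, then $\mathcal E_b(a)=b^2\,\partial_rh/\varrho$.

On a given orbit segment, choose a function $h$ with positive derivative which equals $\varrho/b_0$ near the ends, has a simple pole at each simple zero of $b$, and is smooth elsewhere. If $b$ has a simple zero on the segment, this is possible because every interval of definition has a pole at one end. If not, then $b_0$ has no zero on the segment, and we take $h=\varrho/b_0$. In both cases $a=bh/\varrho$ is smooth, and $\mathcal E_b(a)>0$ except at double zeros of $b$.

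Extend $a$ to nearby segments, keeping $a=1$ near the ends and $a=bh/\varrho$ near the double zeros. By property 2, the required conditions hold on segments close enough to the given one. The operator $\mathcal E_b$ is linear and involves no $x$-derivative of $a$. So we can patch these solutions by a partition of unity in $x$, using $a=1$ near the sides of the flow box.
\end{proof}

For large $K$, it follows from~\eqref{eq:ex} that
$$\alpha_\pm=d\varphi+b_\pm\,\omega\pm Ka_\pm\,\iota_v\Omega$$
are a positive and a negative contact form. Both are positive on the horizontal lift $\tilde v$ of $v$, wherever $v\neq0$. Over the zeros of $v$, both equal $b_0\,\omega\neq0$. So the pair is positive.

By Giroux~\cite[\S4]{Gir01}, an invariant contact structure on a circle bundle over a closed surface of positive genus is universally tight if the curves over which the fibers are Legendrian cut off no disk. By property 1, both contact structures are universally tight.

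\subsection{Proof of Theorem~\ref{thm:example}}

Take a small circle around $o$, transverse to $v$, on which $b_\pm>0$. Flow it along $v$ to get an annulus $S^1_x\times[0,r_0]$. By property 3 and compactness, for large $r_0$ and some $\epsilon>0$, each radial segment contains a point $(x,r(x))$ where both $b_\pm\leq-\epsilon$.

A vector on which both $\alpha_\pm$ are positive is positively transverse to $\eta_u$. Hence every $C^0$-foliation $\mathcal G$ close enough to $\eta_u$ has the following properties. It is transverse to $\tilde v$ over the annulus. The fibers over $r=0$ are positive transversals. The fibers over the points $(x,r(x))$ are negative transversals.

Consider the foliation induced by $\mathcal G$ on $W_x=\pi^{-1}(\{x\}\times[0,r_0])$. Its return map, in the negative direction of the fiber, sends $[0,r(x)]$ into its interior. So it has a lowest closed leaf $\ell_x$.

Closed leaves of $W_x$ below the top boundary continue, within leaves of $\mathcal G$, to closed leaves of the nearby $W_{x'}$. This continuation preserves their order, and they never meet the transversal $r=0$. A closed leaf below the continuation of $\ell_x$ would thus continue back to a closed leaf below $\ell_x$. So $\ell_x$ continues to $\ell_{x'}$, and the union of the $\ell_x$ is a torus leaf of $\mathcal G$.

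This torus bounds a solid torus around the fiber over $o$. By Novikov's theorem, the solid torus contains a Reeb component. Its core is homologous to a multiple of the fiber, which is a torsion class when the bundle is nontrivial. \qed

\end{document}
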